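# The Prime Graph Question, the Spectrum Problem, and the Zassenhaus conjecture for units of a given order

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every finite group $G$, we prove that each normalized unit of prime order in $\mathbb ZG$ is rationally conjugate to an element of $G$, and that the Prime Graph Question has a positive answer. In the other direction, we answer the Spectrum Problem negatively, and for every composite $n$ we construct a counterexample of order $n$ to the Zassenhaus conjecture. All the counterexamples are in group rings of simple groups.

## 1. Introduction

Let $G$ be a finite group and $V(\mathbb ZG)$ the group of units of augmentation 1 in $\mathbb ZG$. For $u=\sum u_hh$, let $\varepsilon_g(u)=\sum_{h\sim g}u_h$, where $\sim$ denotes conjugacy in $G$. "Rationally conjugate" means conjugate in $\mathbb QG$. Three questions, in decreasing strength, have guided the study of torsion units; see [MR].

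- **Zassenhaus conjecture.** Is every torsion element of $V(\mathbb ZG)$ rationally conjugate to an element of $G$?
- **Spectrum Problem.** Is its order the order of an element of $G$?
- **Prime Graph Question** (Kimmerle). Is this so for orders $pq$, with $p\ne q$ prime?

**Previous results.** The Zassenhaus conjecture holds for nilpotent groups [We] and fails for certain metabelian groups [EM1]. No counterexample was known in a simple group, or with a unit of prime power order. For units of prime order $p$, Eisele and Margolis proved the conjecture when $p^2\nmid|G|$ [EM2].

The Spectrum Problem has a positive answer for prime power orders [CL] and for solvable groups [H2].

The Prime Graph Question was reduced to almost simple groups in [KK]. It was settled for solvable groups [Ki], for alternating socle [BM], when $p^2\nmid |G|$ [CM], and for certain groups with socle $\mathrm{PSL}_2(q)$ [EM3].

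**New results.**

**Theorem A.** *Let $G$ be any finite group, let $u\in V(\mathbb ZG)$ have order $n$, and let $p\mid n$ be prime. Then $u^{n/p}$ is rationally conjugate to an element $x\in G$, and for all $g\in G$*
$$\sum_{h^{n/p}\sim g}u_h=\begin{cases}1&\text{if } g\sim x,\\0&\text{otherwise.}\end{cases}$$
*In particular, the Zassenhaus conjecture holds for all units of prime order.*

**Theorem B.** *Let $p\neq q$ be primes and $a\ge1$. If $V(\mathbb ZG)$ has an element of order $p^aq$, then so does $G$. In particular, the Prime Graph Question has a positive answer for every finite group.*

**Theorem C.** *The Spectrum Problem has a negative answer. For infinitely many products $n$ of four distinct primes, there is a finite simple group $G$ such that $V(\mathbb ZG)$ has an element of order $n$ and $G$ does not.*

**Theorem D.** *For every composite $n$ there are a finite simple group $G$ and a unit $u\in V(\mathbb ZG)$ of order $n$ that is not rationally conjugate to an element of $G$. If $n=p^k$ with $k\ge4$, we can also arrange that the coefficients of $u$ at the elements of order $p$ have nonzero sum.*

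So, for $n>1$, the Zassenhaus conjecture holds for units of order $n$ in all finite groups **if and only if $n$ is prime**.

Several related questions are settled as well.

- Theorem B answers the $N$-Prime Graph Question positively, by [Ve].
- Theorem C answers the Kimmerle Problem of [MR] negatively.
- Theorem D shows that a $p$-subgroup of $V(\mathbb ZG)$ need not be rationally conjugate into $G$, a question recalled in [EM2]. Its last sentence disproves Bovdi's conjecture [Bo].

The proofs use neither computers nor the classification of finite simple groups. The groups in Theorems C and D are $\mathrm P\Omega^+_{2m}(\ell)$ for large $m$ and $\ell$, which we do not make explicit. Section 3 proves Theorems A and B, and Sections 4–7 prove Theorems C and D.

## 2. Bimodules

Let $C=\langle c_0\rangle$ be cyclic of order $n$. For each prime $p$, identify the roots of unity in $\overline{\mathbb Q}_p$ with those in $\mathbb C$. Write $h_p$ for the $p$-part of a group element $h$.

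For a finite group $H$, an *$H$-bimodule* is a $\mathbb Z_p[C\times H]$-lattice $M$ that is projective over $\mathbb Z_pH$. We also view $H$ as acting on the right. Call $M$ *null* if $M^H=0$; equivalently, its $H$-coinvariants vanish.

Write $[h]$ for the conjugacy class of $h$, extend this notation linearly, and put
$$\tau_M(c)=\frac1{|H|}\sum_{h\in H}\chi_M(c,h)[h].$$
If $f$ is the character of a module $S$, then $f(\tau_M(c))$ is the trace of $c$ on $M\otimes_HS$. The same holds for Brauer characters when $c$ is $p$-regular. Inducing $M$ to an overgroup of $H$ replaces each class in $\tau_M$ by the class containing it.

If $M=\mathbb Z_pH$ and $c_0$ acts by left multiplication by a unit $u$, then $\tau_M(c_0^i)=[u^i]$. In particular, a homomorphism $\varphi:C\to H$ gives a bimodule $M_\varphi$ with $\tau_{M_\varphi}(c)=[\varphi(c)]$.

We use these standard facts.

- **(F1)** For a bimodule $M$, the module $\mathbb Z_pC\otimes M$ is induced from $M|_H$, hence projective.
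- **(F2)** Suppose $\gamma$ is $p$-singular and a lattice is projective over the subgroup of order $p$ of $\langle\gamma\rangle$. Then it is projective over $\langle\gamma\rangle$, so its character vanishes at $\gamma$.
- **(F3)** Projective $\mathbb Z_p\Gamma$-lattices are determined by their characters. A virtual $\mathbb Q_p\Gamma$-module whose character vanishes on $p$-singular elements is an integer combination of them [Se, §16].
- **(F4)** Let $u\in V(\mathbb ZG)$ have order $n>1$. Then $\varepsilon_1(u)=0$ (Berman–Higman), and $\varepsilon_h(u)=0$ unless $h^n=1$ [H1]. Moreover, $u$ is rationally conjugate to an element of $G$ if and only if each $[u^d]$ is a single class [MRSW].

## 3. Proofs of Theorems A and B

Fix $p\mid n$, and put $\Gamma=C\times G$ and $z=c_0^{n/p}$. For $g\in G$ with $g^p=1$, let $D_g=\langle(z,g)\rangle$, a group of order $p$. The following lemma is a form of Carlson's connectedness theorem for support varieties [Ca].

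**Lemma 3.1.** *Let $M$ be an indecomposable $G$-bimodule. If $M$ is non-projective over both $D_g$ and $D_{g'}$, then $g\sim g'$.*

*Proof.* Let $\lambda$ be a faithful linear character of $C$, and let $t\in H^2(\Gamma,\mathbb Z)$ be its inflated first Chern class. Up to a factor prime to $n$, the class $t$ is represented by
$$0\to\mathbb Z\to\mathbb ZC\to\mathbb ZC\to\mathbb Z\to0 .$$
After tensoring with $M$, the middle terms are projective by (F1). Hence $t$ becomes invertible in the Tate ring $E^*=\widehat{\operatorname{Ext}}{}^*_{\mathbb Z_p\Gamma}(M,M)$. The ring $E^0$ is a nonzero quotient of $\operatorname{End}_\Gamma(M)$, so it is local, of residue characteristic $p$.

Let $\zeta\in H^{2j}(\Gamma,\mathbb Z)$ with $j\geq1$. Its restriction to $D_g$ is $a_gt^j$ for an integer $a_g$, unique modulo $p$. Restriction is a unital homomorphism from $E^0$ to the nonzero ring $\widehat{\operatorname{Ext}}{}^0_{\mathbb Z_pD_g}(M,M)$, and it kills $\zeta t^{-j}-a_g$. So $\zeta t^{-j}-a_g$ lies in the radical of $E^0$. The same holds for $g'$. Therefore $a_g\equiv a_{g'}\pmod p$.

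Apply this to the Chern classes of a complex representation $\rho$ of $G$. If $\rho(g)$ has eigenvalues $\lambda(z)^{b_1},\dots,\lambda(z)^{b_r}$, then the total Chern class of $\rho$ restricts on $D_g$ to $\prod(1+b_it)$. Hence the polynomial $\prod(X+b_i)\in\mathbb F_p[X]$ is the same for $g$ and $g'$. So $\rho(g)$ and $\rho(g')$ have the same eigenvalues for every $\rho$, and $g\sim g'$. ∎

**Proof of Theorem A.** Let $M=\mathbb Z_pG$ with $c_0$ acting as $u$. Write $M=\bigoplus M_i$ with each $M_i$ indecomposable. Since $M^G$ is the trivial $C$-lattice of rank one, exactly one summand, say $M_0$, is not null. By Lemma 3.1, choose $g_i$ with $g_i^p=1$ such that $M_i$ is projective over $D_g$ whenever $g\not\sim g_i$. Put $x=g_0$.

Let $dN=n/p$, let $h\in G$, and put $g=(h^N)_p$. The subgroup of order $p$ in $\langle(c_0^d,h)\rangle$ is $D_g$ if $g^p=1$, and lies in $G$ otherwise. By (F2),
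$$\chi_{M_i}(c_0^d,h)=0\quad\text{unless }(h^N)_p\sim g_i .$$
The average of $\chi_{M_i}(c_0^d,h)$ over all $h\in G$ is the trace of $c_0^d$ on $M_i^G$. This is $1$ for $i=0$ and $0$ otherwise.

Consequently the linear map $[h]\mapsto[(h^N)_p]$ sends $\tau_{M_0}(c_0^d)$ to $[x]$ and kills the other $\tau_{M_i}(c_0^d)$. It therefore sends $[u^d]$ to $[x]$. By (F4), $(h^N)_p=h^N$ whenever $\varepsilon_h(u^d)\ne0$. Thus
$$\sum_{[h]}\varepsilon_h(u^d)\,[h^N]=[x].$$
Taking $N=1$ gives $[u^{n/p}]=[x]$, so $u^{n/p}$ is rationally conjugate to $x$ by (F4). Taking $d=1$ gives the stated formula. ∎

**Proof of Theorem B.** Let $u$ have order $n=p^aq$, and let $t_d$ be the sum of its coefficients at the elements of order $d$. By (F4), $t_d=0$ unless $d\mid n$. Theorem A with $g=1$, for the primes $q$ and $p$ respectively, gives
$$\sum_{i\le a}t_{p^i}=0,\qquad t_{p^a}+t_n=1 .$$
The standard congruence $[u^{p^j}]\equiv\sum u_h[h^{p^j}]\pmod p$ gives
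$$\sum_{i<a}t_{p^i}\equiv\varepsilon_1(u^{p^{a-1}})=0\pmod p .$$
Hence $t_n\equiv1\pmod p$, and $G$ has an element of order $n$. ∎

## 4. Three estimates for orthogonal groups

From now on $G=\Omega^+_{2m}(\ell)$, where $m\ge4$ and $\ell$ is an odd prime. Call $H\le G$ *admissible* if $-1\notin H$ and $H$ stabilizes a totally singular subspace of dimension $1$ or $m$.

**Lemma 4.1.** *Let $H$ be admissible, let $p\ne\ell$, and let $S$ be a nontrivial simple $\overline{\mathbb F}_pG$-module. Then $S|_H$ is the direct sum of a free module and a module of dimension $O(\dim S/\ell)$. The implied constant depends only on $m$ and $|H|$.*

*Proof.* Let $U$ be the unipotent radical of the stabilizer of a totally singular subspace of dimension $1$ or $m$. It is elementary abelian. Its character group $\widehat U$ is the natural module for $L=\Omega^+_{2m-2}(\ell)$, or an exterior square for $L=\mathrm{SL}_m(\ell)$. This module is irreducible, and root elements of $L$ act on it as $1+te_\alpha$.

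Decompose $S=\bigoplus_{\psi\in\widehat U}S_\psi$ into eigenspaces. We claim that for every proper subspace $Z\subset\widehat U$,
$$\sum_{0\ne\psi\in Z}\dim S_\psi=O(\dim S/\ell).\tag{1}$$

List the roots of $L$ and repeat the list $\dim U$ times, obtaining $\alpha_1,\dots,\alpha_N$. Put $w(t)=\prod_i(1+t_ie_{\alpha_i})$. For $\psi\neq0$, the coefficients of the polynomial $w(t)\psi$ include the images of $\psi$ under all words of length at most $\dim U$ in the $e_\alpha$. They therefore span $\widehat U$.

Applying a nonzero linear form that vanishes on $Z$ gives a nonzero multilinear polynomial in $t$. Hence $w(t)\psi\in Z$ for at most a fraction $N/\ell$ of all $t\in\mathbb F_\ell^N$. Averaging over $\psi$, at most a fraction $N/\ell$ of each nonzero $L$-orbit lies in $Z$. Since $\dim S_\psi$ is constant on orbits, (1) follows.

By (1), for any root subgroup $X\le U$, the space $S^U$ has codimension $O(\dim S/\ell)$ in $S^X$. The roots of $G$ are $\pm\epsilon_i\pm\epsilon_j$. Two roots that share a signed summand have their root subgroups in a common $U$, and this relation connects all roots. Since root subgroups generate $G$, the space $S^G=0$ has codimension $O(\dim S/\ell)$ in $S^X$. Hence $\dim S^U=O(\dim S/\ell)$ for every $U$.

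Finally, take $U$ normalized by $H$. We may assume $\ell>|H|$. The kernel of the action of the parabolic subgroup on $U$ lies in $\pm U$, so $H$ acts faithfully on $\widehat U$. Apply (1) to the fixed space of each $h\in H\setminus\{1\}$. The $S_\psi$ for which $\psi$ has a nontrivial stabilizer in $H$ then have total dimension $O(\dim S/\ell)$. The remaining $S_\psi$ form a free summand. ∎

The next lemma uses the theorems of Steinberg and Curtis [Hu, Ch. 2]. Each simple $\overline{\mathbb F}_\ell G$-module comes from a simple $\mathrm{Spin}_{2m}$-module with restricted highest weight, and it is simple over the Lie algebra $\mathfrak g$.

**Lemma 4.2.** *Given $m,n$ and $\eta>0$, there is $b$ with the following property. If $\ell>b$ and $S$ is a simple $\overline{\mathbb F}_\ell G$-module with $\dim S>b$, then its Brauer character $f$ satisfies $|f(h)|\le\eta\dim S$ for all $h\neq\pm1$ with $h^n=1$.*

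*Proof.* Let $\Phi$ be the root system. For $\alpha\in\Phi$, let $S(\alpha,k)$ be the sum of the weight spaces $S_\mu$ with $\langle\mu,\alpha^\vee\rangle\in[-k,k]$ modulo $\ell$. We first show that, for fixed $k$,
$$\dim S(\alpha,k)=o(\dim S)\quad\text{as }\ell,\ \dim S\to\infty.\tag{2}$$

Fix an integer $R\geq1$ and a root $\beta$ not orthogonal to $\alpha$. For large $\ell$, the operators $e_\beta^{(2k+1)i}$ with $1\le i\le R$ map $S(\alpha,k)$ into pairwise disjoint sets of weight spaces. So one of them has rank at most $\dim S/R$ on $S(\alpha,k)$. The same is then true of $e_\beta^K$, where $K=(2k+1)R$.

A nonzero weight vector $v$ killed by $e_\beta^K$ and $e_{-\beta}^K$ lies in $S(\beta,2K)$. Indeed, take $j<K$ maximal with $v'=e_\beta^jv\ne0$. Then $v'$ is killed by $e_\beta$ and by $e_{-\beta}^{K+2j}$. By the $\mathfrak{sl}_2$ relations, its $\beta^\vee$-weight lies in $[0,K+2j-1]$ modulo $\ell$, which proves the assertion.

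Now repeat the rank estimate with $(\beta,2K)$ in place of $(\alpha,k)$, and put $K'=(4K+1)R$. In type $D_m$, every root $\gamma$ is non-orthogonal to some root $\beta$ that is non-orthogonal to $\alpha$. So $S(\alpha,k)$ has a torus-stable subspace of codimension at most $2|\Phi|\dim S/R$ that is killed by all $e_\gamma^{K'}$.

If this subspace contains a weight vector $v\neq0$, then $S=U(\mathfrak g)v$. The associated graded ideal of the annihilator of $v$ contains the Cartan subalgebra and all $e_\gamma^{K'}$. This forces $\dim S\le (K')^{|\Phi|}$. So the subspace is zero when $\dim S$ is large. As $R$ is arbitrary, (2) follows.

Conjugate $h$ into the maximal torus, and choose $\alpha$ with $\alpha(h)\ne1$. Consider a composition factor of $S$ for the rank one Levi subgroup belonging to $\alpha$. By Steinberg's tensor product theorem for $\mathrm{SL}_2$, its weights split into $\alpha$-strings of a common length $k_0+1$, and they pair with $\alpha^\vee$ into $[-k_0,k_0]$ modulo $\ell$.

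Each string contributes to $f(h)$ a geometric sum whose ratio is a nontrivial $n$-th root of unity. This sum has absolute value at most $n$. Separating $k_0\le k$ from $k_0>k$ gives
$$|f(h)|\le\dim S(\alpha,k)+n\dim S/k .$$
Choose $k$ large and apply (2). ∎

Let $\chi_\lambda$ be the irreducible character of the compact group $\mathrm{SO}(2m)$ with highest weight $\lambda_1\ge\dots\ge\lambda_{m-1}\ge|\lambda_m|$. Put $|\lambda|=\sum|\lambda_i|$.

**Lemma 4.3.** *For each $\epsilon>0$ there is $\delta>0$ such that, for all large $m$, all $\lambda$ and all $t\in\mathrm{SO}(2m)$,*
$$\frac{|\chi_\lambda(t)|}{\chi_\lambda(1)}\le\big(\kappa+(1-\kappa)\sigma^2+\epsilon\big)^{|\lambda|/2}+e^{-\delta m},\qquad \sigma=\frac{|\operatorname{tr}t|}{2m},\quad\kappa=\frac{\min(|\lambda|,m)}{2m}.$$

*Proof.* After conjugating by a reflection, we may assume $\lambda_m\ge0$. Let $v_1,\dots,v_m\in\mathbb C^{2m}$ be unit vectors of weights $\epsilon_1,\dots,\epsilon_m$. Put $a_i=\lambda_i-\lambda_{i+1}$, with $\lambda_{m+1}=0$. Then
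$$v=\bigotimes_i(v_1\wedge\dots\wedge v_i)^{\otimes a_i}$$
is a unit highest weight vector of weight $\lambda$. Let $k=sts^{-1}$ with $s$ Haar-random. By Schur's lemma, $\chi_\lambda(t)/\chi_\lambda(1)=\mathbb E\langle kv,v\rangle$.

Let $\pi_i$ be the orthogonal projection onto $\langle v_1,\dots,v_i\rangle$. Put $F_i=\|\pi_ik\pi_i\|^2/i$, using the Hilbert–Schmidt norm. The number $\langle kv,v\rangle$ is the product of the $a_i$-th powers of the determinants of the compressions $\pi_ik\pi_i$. The AM–GM inequality for their singular values gives
$$|\langle kv,v\rangle|\le\prod_iF_i^{\,ia_i/2}.$$
Here $\sum ia_i=|\lambda|$, and only indices $i\le\min(|\lambda|,m)$ contribute.

The module $\operatorname{End}(\mathbb C^{2m})$ is the sum of the scalars, the traceless symmetric square and the exterior square. On the last two, the character ratio at $t$ is $\sigma^2+O(1/m)$. We have $iF_i=\langle k\pi_ik^{-1},\pi_i\rangle$, and the scalar component of $\pi_i$ has squared norm $i^2/2m$. Hence
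$$\mathbb EF_i=\tfrac i{2m}+\big(1-\tfrac i{2m}\big)\sigma^2+O(1/m).$$

Each $F_i$ is $4$-Lipschitz in $s$. By concentration of measure on $\mathrm{SO}(2m)$ [Me, Thm. 5.17], it exceeds its mean by $\epsilon/2$ with probability at most $e^{-\delta_0\epsilon^2m}$, for an absolute constant $\delta_0>0$. A union bound over $i$ finishes the proof. ∎

## 5. A realization theorem

Fix $m\geq 4$, $n\geq2$, and finitely many characters $\beta_w$ of virtual $\mathbb QC$-modules with $\sum_w\beta_w=1$. Let $\ell$ run through an infinite set of primes. For each $\ell$, suppose we have homomorphisms $\varphi_w:C\to G$ with admissible images. Put
$$\tau(c)=\sum_w\beta_w(c)[\varphi_w(c)].$$

**Theorem 5.1.** *Assume the following.*

**(a)** *The class $[1]$ does not occur in $\tau(c)$ for $c\neq1$.*

**(b)** *For each prime $p\mid n$ there is a homomorphism $\varphi:C\to G$, with admissible image and kernel of order prime to $p$, such that for all $p$-singular $c$*
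$$\sum_w\beta_w(c)[\varphi_w(c)_p]=[\varphi(c)]+\sum_jk_j\tau_{N_j}(c).$$
*Here $k_j\in\mathbb Z$, and $N_j$ is a null bimodule for an admissible subgroup $H_j$. The number of terms, $|k_j|$, $|H_j|$ and $\operatorname{rank}N_j$ are bounded independently of $\ell$.*

**(c)** *For the Brauer character $\chi$ of each Weyl module of $\mathrm{SO}_{2m}(\overline{\mathbb F}_\ell)$, the virtual character $c\mapsto\chi(\tau(c))$ is a character of $C$.*

*Then for all large $\ell$ there is $u\in V(\mathbb ZG)$ of order $n$ with $[u^i]=\tau(c_0^i)$ for all $i$. Its image in the integral group ring of the simple group $\mathrm P\Omega^+_{2m}(\ell)$ also has order $n$.*

In (c), for highest weight $\lambda$ and $h$ of order prime to $\ell$, we have $\chi(h)=\chi_\lambda(\hat h)$ for an element $\hat h\in\mathrm{SO}(2m)$ whose eigenvalues lift those of $h$.

*Proof.* Put $\Gamma=C\times G$ and $\theta=\sum_w\beta_w\chi_{M_{\varphi_w}}$. This is the character of a virtual $\mathbb Q\Gamma$-module, and its restriction to $G$ is the regular character. We realize $\theta$ by a bimodule at every prime, and then glue. Implied constants are independent of $\ell$, of $p$, and of the simple module under consideration.

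**Step 1: multiplicities.** For irreducible $p$-Brauer characters $\xi$ of $C$ and $f$ of $G$, consider the Luthar–Passi type expression (cf. [H1])
$$\mu(\xi,f)=\frac1n\sum_{c\ p\text{-regular}}\xi(c)f(\tau(c)).$$
By (a) and Lemma 4.1,
$$\mu(\xi,f)=\big(\tfrac1n+O(1/\ell)\big)f(1)\qquad(p\ne\ell,\ f\ne1).\tag{3}$$

For $p=\ell$ large we have $\mu(\xi,f)\geq0$. When $f(1)$ exceeds a fixed bound $b$, this follows from (a) and Lemma 4.2. When $f(1)\le b$, the restricted highest weight $\lambda$ satisfies $\langle\lambda,\alpha^\vee\rangle<b$ for all simple roots $\alpha$. For large $\ell$ it lies in the lowest alcove, where Weyl modules are simple, and (c) applies.

**Step 2: primes $p\nmid n$.** Here $\theta$ vanishes on $p$-singular elements, so it is virtually projective by (F3). The multiplicities of the indecomposable projective characters in $\theta$ are the numbers $\mu(\xi,f)$. They are nonnegative by Step 1; for $f=1$ they are $0$ or $1$. So $\theta$ is the character of a projective $\mathbb Z_p\Gamma$-lattice.

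**Step 3: primes $p\mid n$.** Write $\chi\equiv\chi'$ if two class functions agree on the $p$-singular elements of $\Gamma$.

Let $H=\varphi_w(C)$, and let $e'$ be the averaging idempotent of its $p'$-part. Then $\varphi_w(c)e'=\varphi_w(c)_pe'$. So $[\varphi_w(c)]-[\varphi_w(c)_p]$ is the difference of the traces of two null bimodule structures on $\mathbb Z_pH(1-e')$. Tensoring a null bimodule with a $C$-lattice keeps it null. After enlarging the list of $N_j$, condition (b) therefore gives $\tau(c)=[\varphi(c)]+\sum k_j\tau_{N_j}(c)$ for $p$-singular $c$. Together with (F2), this yields
$$\theta\equiv\chi_{M_\varphi}+\sum_jk_j\chi_{\operatorname{Ind}N_j}.\tag{4}$$

Let $S$ run over the nontrivial simple $\mathbb F_pG$-modules. Regard $S$ as a vector space over the field $F=\operatorname{End}_G(S)$, of dimension $d_S$. Lemma 4.1 applies to it, since field extension preserves the number of free summands.

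For a $G$-bimodule $M$, put $M(S)=M\otimes_GS$. Call $M$ *small* if each $FC$-module $M(S)$ is the direct sum of a projective module and a module of dimension $O(d_S/\ell)$. By Lemma 4.1, $M_\varphi$ is small.

Call a virtual character *negligible* if it is $\equiv$ the character of a small null bimodule. Let $I$ be the augmentation ideal of $\mathbb Z_pC$. Then $\chi_{I\otimes M}\equiv-\chi_M$ by (F1). So bounded integer combinations of negligible characters are negligible.

*Claim: the sum over $j$ in (4) is negligible.*

Fix $j$, and write $N=N_j$ and $H=H_j$. By Lemma 4.1,
$$S=\Big(\bigoplus_{h\in H}hW_{j,S}\Big)\oplus S_0,\qquad\dim S_0=O(d_S/\ell),$$
for a subspace $W_{j,S}$ and an $H$-submodule $S_0$. By idempotent lifting, choose an idempotent $e_j\in\mathbb Z_pG$ that kills the trivial simple module and has $e_jS=W_{j,S}$ for all $S$. Let $N'$ be the kernel of the surjection
$$(N|_C\otimes e_j\mathbb Z_pG)\ \oplus\ (\mathbb Z_pC\otimes\operatorname{Ind}N)\longrightarrow\operatorname{Ind}N=N\otimes_H\mathbb Z_pG,$$
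given by $x\otimes a\mapsto x\otimes a$ on the first summand and by the augmentation on the second.

This surjection splits over $G$, so $N'$ is a null bimodule. After tensoring with $S$, the first summand maps isomorphically onto a complement of $N\otimes_HS_0$. Hence $N'(S)$ is the kernel of a surjection from a free $FC$-module onto $N\otimes_HS_0$. Its non-projective part has dimension at most $n\dim(N\otimes_HS_0)$, so $N'$ is small.

Modulo negligible characters, we may thus replace $\operatorname{Ind}N_j$ by $N_j|_C\otimes e_j\mathbb Z_pG$. Let $P_S$ be the indecomposable projective right $\mathbb Z_pG$-module with $P_S\otimes_GS\ne0$. The sum in (4) becomes
$$\sum_S\psi_S\otimes\chi_{P_S},\qquad\psi_S(c)=\sum_jk_j\dim(W_{j,S})\,\chi_{N_j}(c,1).$$

For $p$-singular $c$, the number $\sum_jk_j\chi_{N_j}(c,1)/|H_j|$ is the coefficient of $[1]$ in $\tau(c)-[\varphi(c)]$, which is zero. Since $\dim W_{j,S}=d_S/|H_j|+O(d_S/\ell)$, we get $\psi_S(c)=O(d_S/\ell)$.

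The characters of $\mathbb Z_pC$-lattices, restricted to the $p$-singular elements, form a fixed discrete group of functions; negatives come from tensoring with $I$. Expanding in a basis of this group shows that $\psi_S$ agrees on $p$-singular elements with the character of a lattice $L_S$ of rank $O(d_S/\ell)$. The bimodule $\bigoplus_SL_S\otimes P_S$ is small and null. This proves the claim.

So $\theta\equiv\chi_M$ for a small bimodule $M$ with $M^G\cong\mathbb Z_p$ trivial. Remove all projective summands from $M$. This preserves these properties, because the trivial $C$-lattice is not projective.

Now no $M(S)$ has a nonzero projective summand. To see this, let $\operatorname{Tr}$ denote summation over $C$-conjugates. By Higman's criterion, the ideal $\operatorname{Tr}(\operatorname{End}_GM)$ of $\operatorname{End}_\Gamma M$ contains no nonzero idempotent, so it lies in the radical. The map $\operatorname{End}_GM\to\operatorname{End}_FM(S)$ is onto, since $M$ is projective over $G$. Hence $\operatorname{Tr}(\operatorname{End}_FM(S))$ is nilpotent, which excludes projective summands. It follows that $\dim M(S)=O(d_S/\ell)$.

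By (F3), $\theta-\chi_M$ is virtually projective, with multiplicities
$$\mu(\xi,f)-\frac1n\sum_{c\ p\text{-regular}}\xi(c)f(\tau_M(c)).$$
For $f=1$ this is zero. For $f\ne1$ the subtracted term is $O(f(1)/\ell)$, so the multiplicity is positive by (3). Adding a projective lattice to $M$ therefore gives a bimodule with character $\theta$.

**Step 4: gluing** (compare [EM1]). By Step 2, $\theta$ is a character, and hence is afforded by a $\mathbb Q\Gamma$-module. This module is $\mathbb QG$, with $c_0$ acting as a unit $u_0$ such that $u_0^n=1$ and $[u_0^i]=\tau(c_0^i)$.

Each local bimodule is free of rank one over $\mathbb Z_pG$, by (F3). So there are $a_p\in(\mathbb Q_pG)^\times$, almost all equal to $1$, with $a_p^{-1}u_0a_p\in\mathbb Z_pG$.

Put $e=\frac1n\sum_iu_0^i$. By (3) for a prime not dividing $|\Gamma|$, the idempotent $e$ is nonzero in every Wedderburn component. The group $(1-e)+(e\mathbb Q_pGe)^\times$ centralizes $u_0$. Reduced norms over $p$-adic fields are surjective, so this group has every possible reduced norm. We may therefore assume that all $a_p$ have reduced norm $1$.

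The group $G$ has no irreducible character of degree $2$, so $\mathbb QG$ has no quaternion component. By strong approximation [PR, Thm. 7.12], the reduced norm one group of $\mathbb QG$ is dense in its finite adelic points. Choose $a\in(\mathbb QG)^\times$ with $a\in a_p(\mathbb Z_pG)^\times$ for all $p$. Then $u=a^{-1}u_0a$ lies in every $\mathbb Z_pG$, hence in $\mathbb ZG$, and it has augmentation $1$.

For $c\neq1$, neither $[1]$ nor $[-1]$ occurs in $\tau(c)$. This gives both assertions about orders. ∎

## 6. Proof of Theorem C

**The group.** Let $T$ be a large integer. There are $\gg T/\log T$ primes $p\equiv3\pmod4$ with $T\le p-1<2T$. By the pigeonhole principle, four distinct ones satisfy
$$p_1+p_2=p_3+p_4 .$$
Put $n=p_1p_2p_3p_4$ and $2m=\sum(p_i-1)$, so that $4T\le2m<8T$. Let $\ell$ run over the primes that are primitive roots modulo $p_1,p_2,p_3$ and have order $(p_4-1)/2$ modulo $p_4$. There are infinitely many, by Dirichlet's theorem.

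**Lemma 6.1.** *Neither $G$ nor $\mathrm P\Omega_{2m}^+(\ell)$ has an element of order $n$.*

*Proof.* Since $n$ is odd, it suffices to treat $G$. Suppose $h\in G$ has order $n$. The natural module is the orthogonal sum of the spaces $V_k$, for $k\mid n$, on which the eigenvalues of $h$ have order $k$. The eigenvalues are stable under $\ell$-th powers and inversion, and $\ell$ and $-1$ generate $(\mathbb Z/p_i)^\times$ for each $i$. So $\dim V_k$ is divisible by $\operatorname{lcm}\{p_i-1:p_i\mid k\}$.

The least common multiple $L$ of $j\ge2$ distinct integers in $[T,2T)$ exceeds their sum. Indeed, if $a$ is the largest, dividing $L$ by each of them gives $j$ distinct integers in $[L/a,2L/a)$, so $L\ge ja$.

Counting dimensions, the natural module must be $\bigoplus_iV_{p_i}$ with $\dim V_{p_i}=p_i-1$. For $i\le3$ the space $V_{p_i}$ has minus type, because $p_i\nmid|\mathrm O^+_{p_i-1}(\ell)|$. The space $V_{p_4}$ is the sum of two irreducible $\langle h\rangle$-submodules that are not self-dual. These are totally singular, so $V_{p_4}$ has plus type. The total type is minus, a contradiction. ∎

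**The virtual unit.** Write $C=C_1\times\dots\times C_4$ with $|C_i|=p_i$, and write its elements as $c=(c_1,\dots,c_4)$. Let $I_i$ be the sum-zero submodule of the regular module of $C_i$, with its standard quadratic form.

Let $w=\prod x_i^{a_i}$ be a monomial with $\sum a_i(p_i-1)\le2m$. Define $\rho_w:C\to\mathrm{SO}(2m)$ as the sum of $\bigoplus I_i^{a_i}$ and a trivial representation. Then
$$\operatorname{tr}\rho_w(c)=2m-\sum_{i:\,c_i\ne1}a_ip_i.\tag{5}$$

Put $X=x_1x_2$ and $Y=x_3x_4$. Call $w$ *allowed* if it is a proper divisor of $XY$, or a divisor of $X^2$ or $Y^2$. For each allowed $w$ there is $\varphi_w:C\to G$ with admissible image and with the same eigenvalues as $\rho_w$.

- For $w=X^2$ or $Y^2$, act on a maximal totally singular subspace by $I_1\oplus I_2$ or $I_3\oplus I_4$ respectively, and dually on a complementary one.
- Otherwise the trivial summand has dimension at least $T$. Choose its type so that the total type is plus. It contains a nonzero singular vector.

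The images lie in $\Omega$ because $n$ is odd.

Choose integers $r,s$ with $r+s=1$, $p_1p_2\mid r$, $p_3p_4\mid s$ and $|r|,|s|\le n$. Let $\iota_{12}$ be the indicator function of $\{c:c_1\ne1\ne c_2\}$, and define $\iota_{34}$ similarly. Since $p_1p_2\iota_{12}=(p_1-\mathrm{reg}_{C_1})(p_2-\mathrm{reg}_{C_2})$, the function $r\iota_{12}$ is the character of a virtual $\mathbb QC$-module. The same holds for $s\iota_{34}$.

Put $A=(x_1-1)(x_2-1)$ and $B=(x_3-1)(x_4-1)$. Define the $\beta_w$ by
$$\sum_w\beta_ww=XY-AB+r\iota_{12}\,B(A-X+Y)+s\iota_{34}\,A(B-Y+X).\tag{6}$$
Only allowed monomials occur, and setting all $x_i=1$ gives $\sum\beta_w=1$. This defines $\tau$.

If $c_i=1$, then setting $x_i=1$ does not change any eigenvalues at $c$. Therefore, as a formal combination of multisets of eigenvalues, $\tau(c)$ is given by
$$\begin{cases}XY&\text{if $c$ does not generate }C,\\ XY+(rB-sA)(Y-X)&\text{if $c$ generates }C,\end{cases}\tag{7}$$
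where $w$ stands for $\rho_w(c)$. We now check the hypotheses of Theorem 5.1.

**(a)** The representation $\rho_{XY}$ is faithful, and the second polynomial in (7) has no constant term.

**(b)** The $p_i$-part of $\varphi_w$ has the same eigenvalues as $\varphi_{x_i^{a_i}}$. Semisimple elements of odd order with the same eigenvalues are conjugate in $\mathrm O^+_{2m}(\ell)$ [Wa]. Here they are conjugate in $G$, because their fixed spaces have dimension at least $2$ and so admit isometries of every determinant and spinor norm.

Taking $p_i$-parts thus amounts to setting $x_j=1$ for all $j\ne i$. Then $A=B=0$, and (6) becomes $x_i$. So (b) holds with $\varphi=\varphi_{x_i}$ and no $N_j$.

**(c)** First suppose $|\lambda|\le T$. Then $\lambda_m=0$. By the orthogonal Jacobi–Trudi formula, $\chi_\lambda(t)$ is a polynomial in $\operatorname{tr}(t^j)$ for $1\le j\le T$.

If $c$ generates $C$, then so does each of these $c^j$. By (5) and the relation $p_1+p_2=p_3+p_4$, the character $\chi_\lambda$ takes the same value on $\rho_{wX}(c)$ and $\rho_{wY}(c)$, for every divisor $w$ of $X$ or $Y$. So (7) gives $\chi_\lambda(\tau(c))=\chi_\lambda(\rho_{XY}(c))$ for all $c$. This is a character of $C$.

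Now suppose $|\lambda|>T$. For $c\ne1$, $\tau(c)$ is a combination of non-identity classes whose coefficients have total absolute value at most $40n$. By (5), their traces lie in $[-4,2m-T]$, so $\sigma\le7/8$. Lemma 4.3 with $\epsilon=0.01$ gives
$$\sum_{c\ne1}|\chi_\lambda(\tau(c))|\le40n^2\big(0.9^{T/2}+e^{-\delta m}\big)\chi_\lambda(1)<\chi_\lambda(1)$$
for large $T$, since $n\le16T^4$ and $m\geq 2T$. Hence every linear character of $C$ has positive multiplicity.

Fix such a $T$ and let $\ell\to\infty$. Theorem 5.1 gives a normalized unit of order $n$ in $\mathbb Z[\mathrm P\Omega_{2m}^+(\ell)]$. With Lemma 6.1, this proves Theorem C. ∎

## 7. Proof of Theorem D

Prime power orders need a further source of null bimodules. Let $Q\subset\mathrm{SU}(2)$ be the binary tetrahedral group if $p=2$, and the binary dihedral group of order $4p^2$ if $p$ is odd. Then $Q$ has an element of order $p^2$, and its abelianization has order prime to $p$.

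**Lemma 7.1.** *Let $n$ be a power of $p$, and let $\varphi:C\to Q$ have image of order $k$, where $k^2\mid n$. There is a null $Q$-bimodule $N$ with $\tau_N(c)=[1]-[\varphi(c)]$ for all $c\ne1$.*

*Proof.* Let $\Gamma=C\times Q$ act on $S^3=\mathrm{SU}(2)$ by $s\mapsto\varphi(c)sh^{-1}$. Let $X_\varphi$ be the chain complex of this action, in the derived category of $\mathbb Z_p\Gamma$. Its homology is trivial of rank one in degrees $0$ and $3$. So $X_\varphi$, with its augmentation, is determined by a class in $H^4(\Gamma,\mathbb Z_p)$, namely the Euler class of the representation $\mathbb R^4$.

A maximal torus of $\mathrm{SU}(2)\times\mathrm{SU}(2)$ acts on $\mathbb R^4$ with weights $x-y$ and $x+y$. The Euler class is therefore $\pm(c_2(\varphi)-c_2(Q))$, a difference of second Chern classes. For a suitable generator $t$ of $H^2(C,\mathbb Z)$,
$$c_2(\varphi)=-(n/k)^2t^2=0\quad\text{in }H^4(C,\mathbb Z)=\mathbb Z/n .$$
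Hence $X_\varphi\cong X_1$ compatibly with augmentations, where the subscript $1$ denotes the trivial homomorphism.

The inclusion $Q\subset S^3$ now gives a morphism $M_\varphi\to X_\varphi\cong X_1$. Let $Y$ be the chain complex of $S^3\setminus Q$, with $C$ acting trivially. There is a triangle $Y\to X_1\to M_1[3]$. By Shapiro's lemma, $\operatorname{Ext}^3_\Gamma(M_\varphi,M_1)$ is the third cohomology of a cyclic group with coefficients in a permutation lattice, so it vanishes. Our morphism therefore lifts to $M_\varphi\to Y$. Let $Z$ be the cone of this lift.

The manifold $S^3/Q$ is a $\mathbb Z_p$-homology sphere, so removing a point makes it acyclic. Thus the augmentations identify the derived $Q$-coinvariants of both $Y$ and $M_\varphi$ with $\mathbb Z_p$. It follows that $Z$ has zero derived $Q$-coinvariants. Also, $Z$ is perfect over $\mathbb Z_pQ$, and its alternating character is $\chi_{M_1}-\chi_{M_\varphi}$.

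Let $P_\bullet$ be a minimal projective resolution of $Z$ over $\mathbb Z_p\Gamma$. Its $Q$-coinvariants form a bounded-below acyclic minimal complex of free modules over the local ring $\mathbb Z_pC$. By Nakayama's lemma they vanish.

Take $N=\operatorname{coker}(P_{j+1}\to P_j)$ for large even $j$. It is projective over $\mathbb Z_pQ$ because $Z$ is perfect, and it is null because $P_j$ is. Its character differs from $\chi_{M_1}-\chi_{M_\varphi}$ by a virtual projective character, which vanishes at $(c,h)$ for $c\ne1$. ∎

Let $n$ be composite, and let $\iota$ be the indicator function of the generators of $C$. Then $n\iota$ is a virtual permutation character, by inclusion–exclusion over the maximal subgroups. We define a group $H=H_1\times H_2$ and a function $\tau$ in two cases.

*Case 1: $n$ has distinct prime divisors $p,q$.* Let $H_1=C\times\langle a\rangle\times\langle y\rangle$ and $H_2=\langle b\rangle$, where $a,b$ have order $p$ and $y$ has order $q$. Put
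$$\tau(c_0^i)=[c_0^i]+n\iota(c_0^i)\big([b^i]-[a^i]-[(by)^i]+[(ay)^i]\big).$$
For each prime $r$, the bracketed sum vanishes on taking $r$-parts.

*Case 2: $n$ is a power of $p$.* Let $H_1=C\times Q$ and $H_2=Q$. Choose $b\in H_2$ of order $p$. Choose $a$ in the factor $Q$ of $H_1$, of order $p^2$ if $p^4\mid n$ and of order $p$ otherwise. Put
$$\tau(c_0^i)=[c_0^i]+n\iota(c_0^i)\big([b^i]-[a^i]\big).$$
By Lemma 7.1, on $C\setminus\{1\}$ the second term is an integer combination of traces of null bimodules.

In both cases, let $H$ act on a set consisting of $2k$ regular orbits and two copies of $H/H_2$. Let $m$ be the size of this set. The permutations are even, so we obtain an admissible embedding
$$H\le\mathrm{SL}_m(\ell)\le\Omega^+_{2m}(\ell).$$
Conditions (a) and (b) of Theorem 5.1 hold by the descriptions above.

On the natural module, the Brauer character at $h\in H\setminus\{1\}$ equals $4|H_1|$ if $h\in H_2$, and $0$ otherwise. So $\sigma\to0$ as $k\to\infty$. Lemma 4.3 then shows that the character ratios at these elements tend to $0$, uniformly over $\lambda\ne0$. Indeed, the base of the power is eventually below $0.6$ for every $\lambda$, and it can be made arbitrarily small for bounded $|\lambda|$. Hence (c) holds for large $k$.

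Fix such a $k$ and take $\ell$ large. Theorem 5.1 gives a normalized unit $u$ of order $n$ in $\mathbb Z[\mathrm P\Omega_{2m}^+(\ell)]$. Among the elements appearing in $\tau(c_0)$, only $b$ has nonzero Brauer character on the natural module. So $b$ is not conjugate to any of the others, even up to sign, and $\varepsilon_b(u)=n$. Hence $u$ is not rationally conjugate to a group element.

In Case 2 with $p^4\mid n$, the element $b$ is the only one of $c_0,a,b$ that has order $p$. So the coefficients of $u$ at the elements of order $p$ sum to $n$. ∎
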